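\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{maintheorem}{Main Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\brk}[1]{\langle #1\rangle}
\newcommand{\calC}{\mathcal C}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calK}{\mathcal K}
\newcommand{\calL}{\mathcal L}
\newcommand{\calT}{\mathcal T}
\newcommand{\calV}{\mathcal V}
\newcommand{\calY}{\mathcal Y}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Sharp decay for the repulsive Coulomb $N$-body problem]{Sharp decay and global asymptotics for the $N$-body Schr\"odinger equation with repulsive Coulomb interactions}
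\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish sharp pointwise decay and global asymptotics for $N$ quantum particles in $\R^3$ with repulsive Coulomb interactions, for every $N$ and arbitrary masses and charges. On the configuration space of dimension $d=3(N-1)$, solutions decay uniformly at the free rate $t^{-d/2}$ as soon as $\brk{x}^\sigma u(0)\in L^2$ for some $\sigma>d/2$. Both exponents are optimal, and no smoothness or energy cutoff is imposed. Dollard's asymptotic formula holds uniformly in space, up to the collision planes. Near these planes, data with Gaussian decay obey a many-body Gamow bound $\exp(-ct^{1/3})$, in which the exponent $1/3$ is optimal.

The proof develops the \emph{good commutator} approach of Oh, Pasqualotto and Tang. We commute to arbitrary order, by realizing the good commutator as a time derivative, and find that the Coulomb interaction makes the resulting energies dissipative to leading order. A \emph{two-scale elliptic analysis} then shows that the solution avoids all collision planes at once, without any induction on clusters.
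\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $H$ be the Hamiltonian of $N\ge2$ particles in $\R^3$ with masses $m_i>0$ and repulsive Coulomb interactions,
\[
H=-\sum_{i=1}^N\frac1{2m_i}\Delta_{x_i}+\sum_{i<j}\frac{q_{ij}}{|x_i-x_j|},\qquad q_{ij}>0 .
\]
We remove the center of mass and work on $X=\{x\in(\R^3)^N:\sum_i m_ix_i=0\}$, with the inner product $\sum_i2m_i\,x_i\cdot y_i$. This is a Euclidean space of dimension $d=3(N-1)$. For a pair $a=(i,j)$, let $x^a$ be the orthogonal projection of $x$ to the three-dimensional orthogonal complement of the \emph{collision plane} $\{x_i=x_j\}$. Then $|x^a|$ is a constant multiple of $|x_i-x_j|$, so that
\begin{equation}\label{eq:H}
H=-\Delta+V,\qquad V(x)=\sum_a\frac{q_a}{|x^a|},\qquad q_a>0.
\end{equation}
This operator is self-adjoint on $H^2(X)$. We consider the initial value problem
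\begin{equation}\label{eq:sch}
\begin{cases}(i\p_t-H)u=0&\text{in }\R\times X,\\ u|_{t=0}=f&\text{on }X.\end{cases}
\end{equation}

The $L^2$ scattering theory of \eqref{eq:sch} is classical \cite{Dol,Der,SS}. This paper answers the corresponding \emph{pointwise} question: do localized solutions decay like free waves, and does Dollard's asymptotic formula hold uniformly in $x$? To our knowledge, this was open for every $N\ge3$. Three features obstruct the usual methods. The potential is long-range; it is singular on the \emph{collision set} $\calC=\bigcup_a\{x^a=0\}$; and it does not decay at all along $\calC$. In particular, near $\calC$ a subsystem may sit at its zero-energy threshold, however large the total energy is.

We show that the answer is yes, for the same weighted $L^2$ data as in the free case. The proof has three ingredients.
\begin{enumerate}[leftmargin=*,label=\arabic*.]
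\item \emph{The good commutator, to all orders.} Oh, Pasqualotto and Tang \cite{OPT}, building on \cite{CGV,RT}, replace the Galilean vector fields by a single second-order operator $\calL$ that contains the potential. They treat one particle in $\R^3$ with potentials decaying faster than $|x|^{-2}$, and commute with $\calL$ once. We commute any number of times. Although $\calL u$ grows linearly in our setting, the commutator has a favorable sign at every order.
\item \emph{Two-scale elliptic analysis.} As in \cite{OPT}, we read off information on $u$ by treating $\calL$ as an elliptic operator, in different ways in different zones. Here the zones are determined by the size of $V(x/t)$. Where it is large, the repulsion makes the solution negligible. Elsewhere we use interior regularity.
\item \emph{Semiclassical rescaling.} The optimal weight corresponds to estimates that are uniform in a semiclassical limit. We obtain them by coupling the commuted equations to Lavine's positive commutator \cite{Lav}.
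\end{enumerate}

\subsection{Main results}

We write $\rho(x)=\min_a|x^a|$ for the distance to $\calC$, and $\|f\|_{(\sigma)}=\|\brk{x}^\sigma f\|_{L^2}$.

\subsubsection{The main theorem for polynomially decaying data}

\begin{maintheorem}\label{thm:1}
Let $N\ge2$, $\sigma>d/2$ and $\|f\|_{(\sigma)}<\infty$. Then $u(t)=e^{-itH}f$ is continuous on $X$ for $t\neq0$, and the following hold.
\begin{enumerate}[leftmargin=*,label=\arabic*.]
\item (Sharp time decay) For all $t\ne0$,
\begin{equation}\label{eq:decay}
\|u(t)\|_{L^\infty}\lesssim|t|^{-\frac d2}\|f\|_{(\sigma)}.
\end{equation}
\item (Improved decay near collisions) For $0\le\nu<2\sigma-d$, $t>0$ and $x\in X$,
\begin{equation}\label{eq:collision}
|u(t,x)|\lesssim t^{-\frac d2}\Big(\frac{\rho(x)}t+t^{-\frac13}\Big)^{\nu}\|f\|_{(\sigma)}.
\end{equation}
\item (Global asymptotics) There is a bounded continuous function $\gamma$ on $X$, vanishing on $\calC$ and with $\|\gamma\|_{L^2}=\|f\|_{L^2}$, such that for $0<\delta<\min\{1,\frac{2\sigma-d}4\}$ and $t\ge1$,
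\begin{equation}\label{eq:asymp}
u(t,x)=t^{-\frac d2}\exp\Big(i\frac{|x|^2}{4t}-iV\big(\tfrac xt\big)\log t\Big)\gamma\big(\tfrac xt\big)+O_{L^\infty}\big(t^{-\frac d2-\delta}\|f\|_{(\sigma)}\big).
\end{equation}
If $\|f\|_{(\sigma)}<\infty$ for every $\sigma$, then $\gamma$ is smooth on $X$ and vanishes to infinite order on $\calC$.
\end{enumerate}
\end{maintheorem}

\begin{remark}\label{rem:1}
Some comments on the statement are in order.
\begin{enumerate}[leftmargin=*]
\item Since $\|\gamma\|_{L^2}=\|f\|_{L^2}$, the rate in \eqref{eq:decay} is attained by every $f\neq0$. The range of weights is also optimal: for $\sigma\le d/2$, \eqref{eq:decay} fails at each fixed time (Proposition~\ref{prop:opt1}).
\item No regularity is assumed, and the data need not vanish on $\calC$ or have finite energy. There is no smallness condition and no spectral hypothesis.
\item Interpolating \eqref{eq:decay} with conservation of mass gives the free rate $|t|^{-d(\frac12-\frac1p)}$ in $L^p$, for $2<p\le\infty$ and $\sigma>d(\frac12-\frac1p)$.
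\item Our estimate is from weighted $L^2$ to $L^\infty$. We do not claim an $L^1\to L^\infty$ bound. We also do not treat attractive interactions, which produce bound clusters and slower decay.
\end{enumerate}
\end{remark}

\subsubsection{The main theorem for data with Gaussian decay}
For two like charges with small relative velocity $v$, the amplitude of a close encounter is suppressed by the Gamow factor $e^{-c/|v|}$. Our second result is a many-body bound of this type for the time-dependent problem.

\begin{maintheorem}\label{thm:2}
For every $\lambda>0$ there is $c>0$ such that, for all $t\ge1$ and $x,v\in X$,
\[
|u(t,x)|\lesssim t^{-\frac d2}\exp\Big(-\frac{c}{\rho(x)/t+t^{-1/3}}\Big)\|e^{\lambda|x|^2}f\|_{L^2},\qquad
|\gamma(v)|\lesssim e^{-c/\rho(v)}\|e^{\lambda|x|^2}f\|_{L^2}.
\]
\end{maintheorem}

Thus $u=O(e^{-ct^{1/3}})$ uniformly in the unbounded region where some two particles are within distance $t^{2/3}$. The exponent $1/3$ cannot be increased, even on a fixed ball and for $f\in C_c^\infty$ (Proposition~\ref{prop:opt2}).

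\subsection{Main ideas}

\subsubsection{The classical vector fields and the good commutator}
The operators $L=x+2it\nabla$ satisfy $[i\p_t-H,L]=2it\nabla V$. This term grows in time along $\calC$, and becomes more singular with each further commutation. The good commutator of \cite{OPT} is
\[
\calL=L\cdot L+4t^2V=4t^2e^{i\frac{|x|^2}{4t}}He^{-i\frac{|x|^2}{4t}},\qquad [i\p_t-H,\calL]=4it(2V+x\cdot\nabla V)=4itV .
\]
Used once, this identity is the pseudo-conformal law. It gives $\|Lu\|_{L^2}\lesssim t^{1/2}$, and hence $L^p$ decay for $2\le p\le\frac{2d}{d-2}$ with \emph{half} of the free exponent; this line of argument goes back to Hayashi and Ozawa \cite{HO87,HO89,Oz}. The size of $\calL u$ cannot be improved, because the logarithmic phase in \eqref{eq:asymp} forces $\calL u\approx4tV(x/t)u$. Moreover, one commutation cannot reach $L^\infty$ when $d\geq4$.

\subsubsection{The good commutator as a time derivative}
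Set $s=1/t$, $v=x/t$, and write $u=t^{-d/2}e^{i|x|^2/4t}w(s,v)$. Then \eqref{eq:sch} becomes
\begin{equation}\label{eq:w}
-i\p_sw=(-\Delta+s^{-1}V)w ,
\end{equation}
and $\frac14\calL u$ corresponds to the right-hand side. So $\calL$ acts on solutions as a multiple of $\p_s$. Powers of $\p_s$, unlike powers of $\calL$ or $L$, never differentiate $V$ in space. We prove that $(s\p_s)^kw$ is bounded in $L^2$ as $s\to0$, for every $k$. The mechanism is that the commutator of $s\p_s$ with $-s\Delta+V$ is the kinetic energy alone. After an integration by parts in time, it contributes a dissipative term to the $k$-th energy; see \eqref{eq:gc-late}.

\subsubsection{Two-scale elliptic analysis}
These bounds say, roughly, that all moments of $-s\Delta+V(v)$ are bounded. Both summands are positive, so each is controlled. The kinetic term gives only an $L^\infty$ bound with a fixed polynomial loss in $t$. The potential term shows that $w$ decays faster than any power of $t$ in the \emph{near-collision zone} $V(v)\ge t^\eps$, which absorbs this loss. In the complementary \emph{separated zone}, each derivative of $V$ costs only $t^\eps$. There we can commute with ordinary derivatives and integrate along the rays $v=\mathrm{const}$, in the manner of Lindblad and Soffer \cite{LS}. Since we control $\Delta w$ pointwise, testing by wave packets \cite{IT,OPT} is not needed.

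\subsubsection{The optimal weight and the Gamow bound}
For data supported in $|x|\le R$, we aim at the bound $\|w\|_{L^\infty}\lesssim R^{d/2+\eps}\|f\|_{L^2}$. Rescaling makes this a semiclassical problem with $\hbar=R^{-1/2}$. The dissipative estimate is effective after the time $t=R^{3/2}$ that the repulsion needs to push the particles apart. Before that time the potential is not perturbative, and we control the commutator by a Morawetz estimate.

For Main Theorem~\ref{thm:2}, we exponentiate the good commutator, that is, we continue $w$ to complex $s$. Equation \eqref{eq:w} is contractive along rays slightly below the real axis. Returning from such a ray to the real axis is a heat flow with potential $V$, to which Agmon's method \cite{Agm} applies. The idea of complex rays is related to dilation analyticity \cite{BC}. The link between Gaussian decay and analyticity through the pseudo-conformal generator appears in \cite{HK}.

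\subsection{Other related works}

\subsubsection{The one-body Coulomb problem}
For $N=2$, \eqref{eq:H} is $-\Delta+q/|x|$ on $\R^3$. Black, Toprak, Vergara and Zou \cite{BTVZ} proved the $L^1\to L^\infty$ estimate with rate $|t|^{-3/2}$ for radial data, using the explicit distorted Fourier transform. A nonradial $L^1\to L^\infty$ bound with a slower rate, due to Black, Toprak and Zou, is reported in \cite{Xie}. Strichartz estimates are due to Mizutani \cite{Miz}, and the attractive case is studied in \cite{GJZ}. Rapid local decay for slowly decaying positive potentials goes back to Yafaev \cite{Yaf} and Nakamura \cite{Nak}. Wang \cite{Wan} obtained subexponential local decay, with exponent $1/3$ for Coulomb tails. Recently, Xie \cite{Xie} used the first pseudo-conformal energy to prove modified scattering in $L^2$ for the Hartree equation with a repulsive Coulomb potential. All of these results concern a single particle in an external field.

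\subsubsection{Many-body scattering}
Modified wave operators were introduced by Dollard \cite{Dol}, and asymptotic completeness for Coulomb systems was proved by Derezi\'nski \cite{Der} and Sigal--Soffer \cite{SS}. The propagation and resolvent estimates of \cite{Ski,GIS} are $L^2$-based and require the energy to avoid thresholds. The free channel Fourier transform is studied in \cite{HS}, and two-cluster thresholds in \cite{SW}. Strichartz estimates for small short-range interactions were proved by Hong \cite{Hon}. Compared with these works, the point of Main Theorem~\ref{thm:1} is that it is pointwise and uniform, both up to zero energy and up to all intersections of collision planes.

\subsection{Organization of paper}
Section~\ref{sec:prelim} contains preliminary facts on $V$ and on equation \eqref{eq:w}. In Section~\ref{sec:main} we state three propositions and deduce Main Theorem~\ref{thm:1} from them. They are proved in the next four sections:
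\begin{itemize}
\item Section~\ref{sec:gc} derives the good commutator identities.
\item Section~\ref{sec:energy} proves the energy estimates.
\item Section~\ref{sec:ell} carries out the two-scale elliptic analysis.
\item Section~\ref{sec:rays} integrates the equation along rays.
\end{itemize}
Main Theorem~\ref{thm:2} is proved in Section~\ref{sec:gamow}. Appendix~\ref{sec:opt} shows that the exponents are optimal.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
We write $\|\cdot\|$ and $\brk{\cdot,\cdot}$ for the norm and inner product of $L^2(X)$, and $\|\cdot\|_\infty$ for the $L^\infty$ norm. For $h>0$ we set $\|g\|_{H^n_h}=\|\brk{h\nabla}^ng\|$. Implicit constants may depend on $N$, the masses and couplings, and the indices and exponents in the statement at hand. They never depend on time or on the parameters $R$ and $\hbar$.

\subsection{The Coulomb potential}
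Outside $\calC$ we have
\begin{equation}\label{eq:V}
V\simeq\rho^{-1},\qquad|\p^\alpha V|\lesssim V^{1+|\alpha|}.
\end{equation}
For $r>0$ let $V_r(v)=\sum_aq_a(|v^a|+r)^{-1}$. Then $V_r\le V$, and
\begin{equation}\label{eq:Vr}
V_r\simeq(\rho+r)^{-1},\quad|\nabla V_r|\lesssim V_r^2,\quad r|\nabla V_r|\le V_r,\quad V_r(v)\le\Big(1+\frac{|v-v'|}r\Big)V_r(v').
\end{equation}
We use two classical inequalities on $\R^3$: Hardy's inequality, and the smoothing estimate $\||y|^{-1}e^{is\Delta}g\|_{L^2(\R\times\R^3)}\lesssim\|g\|_{L^2(\R^3)}$ \cite{KY,Sim92}. Applied in each variable $v^a$, they give
\begin{equation}\label{eq:kato}
\|Vg\|\lesssim\|\nabla g\|,\qquad\int_\R\|Ve^{-is\Delta}g\|^2\ud s\lesssim\|g\|^2 .
\end{equation}
The next lemma is a form of Lavine's estimate \cite{Lav}.

\begin{lemma}[Morawetz estimate]\label{lem:mor}
Let $\hbar>0$, let $I\subset(0,\infty)$ be a compact interval, and let $g\in C^1(I;H^2)$ solve $-i\hbar\p_sg=(-\hbar^2\Delta+s^{-1}V)g+F$. Then
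\[
\int_I\|Vg\|^2\frac{\ud s}s\lesssim\sup_I\|\hbar\nabla g\|\,\Big(\sup_I\|g\|+\hbar^{-1}\int_I\|F\|\ud s\Big).
\]
\end{lemma}

\begin{proof}
Let $\phi(x)=\sum_{i<j}m_im_j|x_i-x_j|=\sum_ac_a|x^a|$. Its gradient in $X$ has components $(\nabla\phi)_i=\frac12\sum_km_k\,e(x_i-x_k)$, where $e(y)=y/|y|$ and $e(0)=0$. The map $e$ is monotone, so keeping only the terms $k=i,j$ gives
\[
(x_i-x_j)\cdot\big((\nabla\phi)_i-(\nabla\phi)_j\big)\ge\tfrac12(m_i+m_j)|x_i-x_j|.
\]
Hence $-\nabla\phi\cdot\nabla V\gtrsim V^2$.

For $\eta>0$, the function $\phi_\eta=\sum_ac_a(|x^a|^2+\eta^2)^{1/2}$ is convex, with $|\nabla\phi_\eta|\lesssim1$ and $|\Delta\phi_\eta|\lesssim V$. Also $\Delta^2\phi_\eta\le0$, because $\Delta^2(|y|^2+\eta^2)^{1/2}=-15\eta^4(|y|^2+\eta^2)^{-7/2}$ on $\R^3$. Let $B=-i(\nabla\phi_\eta\cdot\nabla+\frac12\Delta\phi_\eta)$. By \eqref{eq:kato}, $\|Bg\|\lesssim\|\nabla g\|$ uniformly in $\eta$. The usual commutator computation, valid for $g\in H^2$ by density, gives
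\[
-\hbar\p_s\brk{Bg,g}=\int\Big(2\hbar^2\nabla^2\phi_\eta(\nabla g,\nabla\bar g)-\frac{\hbar^2}2\Delta^2\phi_\eta|g|^2-\frac1s\nabla\phi_\eta\cdot\nabla V|g|^2\Big)\ud v-2\Re\brk{iF,Bg}.
\]
Drop the first two terms, which are nonnegative, and integrate over $I$. Since $|\nabla\phi_\eta\cdot\nabla V|\lesssim V^2$, we may let $\eta\to0$ by dominated convergence.
\end{proof}

\subsection{The pseudo-conformal transform}
Define unitary operators on $L^2(X)$ by
\[
\calT_tg(v)=t^{\frac d2}e^{-it\frac{|v|^2}4}g(tv),\qquad\calF g(v)=(4\pi i)^{-\frac d2}\int e^{-\frac i2v\cdot x}g(x)\ud x,
\]
and set $w(s)=\calT_{1/s}\,u(1/s)$. The formula for the free propagator gives, with $s=1/t$,
\begin{equation}\label{eq:free}
\calT_te^{it\Delta}=\calF e^{is|x|^2/4}=e^{-is\Delta}\calF,\qquad\calT_tV=sV\calT_t .
\end{equation}
The following lemma justifies all differentiations in $s$ in this paper, despite the singularities of $V$.

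\begin{lemma}[Analyticity in $s$]\label{lem:hol}
Let $f\in C_c^\infty(X)$. Then $w$ extends to a holomorphic function from $\{\Re s>0\}$ to $H^2(X)$ that solves \eqref{eq:w}. Moreover, for every $s_1>0$ and $k\ge0$:
\begin{enumerate}[leftmargin=*]
\item $\|w(s+iy)\|\le C(s_1)\|e^{-y|x|^2/4}f\|$ for $s\ge s_1$ and $y\in\R$;
\item $V\p_s^kw\in L^2([s_1,\infty);L^2)$;
\item $\|\p_s^kw(s)\|\to4^{-k}\||x|^{2k}f\|$ as $s\to+\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\calY$ be the space of bounded continuous $g:[s_1,\infty)\to L^2$ with $Vg\in L^2_sL^2_v$. For $\Re z>-s_1/2$, consider the equation
\begin{equation}\label{eq:volterra}
w_z+\calK_zw_z=e^{-is\Delta}\calF\big(e^{iz|x|^2/4}f\big),\qquad\calK_zg(s)=i\int_s^\infty e^{-i(s-s')\Delta}\frac{Vg(s')}{s'+z}\ud s'.
\end{equation}
Here $|s'+z|\ge s'/2$. By \eqref{eq:kato} and the Minkowski and Cauchy--Schwarz inequalities, the part of the integral over an interval $J$ has norm $\lesssim\|1/s\|_{L^2(J)}\|Vg\|_{L^2(J;L^2)}$ in $\calY$. Split $[s_1,\infty)$ into finitely many intervals on which $\|1/s\|_{L^2(J)}$ is small, and solve from right to left. This shows that $1+\calK_z$ is invertible on $\calY$, with a bound depending only on $s_1$. Both $\calK_z$ and the right-hand side of \eqref{eq:volterra} are holomorphic in $z$. So $z\mapsto w_z\in\calY$ is holomorphic, and $\|w_z\|_{\calY}\le C(s_1)\|e^{iz|x|^2/4}f\|$.

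Since $u\in C(\R;H^2)$ and $\|Vw(s)\|=t\|Vu(t)\|$, we have $w\in\calY$ for every $s_1$. By \eqref{eq:free}, Duhamel's formula for $u$ is \eqref{eq:volterra} with $z=0$. Translating in $s$ and using uniqueness, we get $w_z(s)=w(s+z)$ for real $z$. As $s_1$ is arbitrary, this defines the holomorphic $L^2$-valued extension of $w$, and proves (1). Cauchy's estimates in $z$ give (2). They also give (3), because $\|\calK_zw_z(s)\|=O(s^{-1/2})$ uniformly for small $z$.

Equation \eqref{eq:w} holds in $H^{-2}$ for real $s$, and therefore for $\Re s>0$. Write it as $(1-\Delta)w=w-i\p_sw-s^{-1}Vw$. By \eqref{eq:kato} and duality, $V$ maps $L^2\to H^{-1}$ and $H^1\to L^2$. So $w$ is holomorphic with values in $H^1$, and then in $H^2$.
\end{proof}

\section{Proof of Main Theorem~\ref{thm:1}: main objects and the main argument}\label{sec:main}

\subsection{The rescaled solution and its commuted versions}
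In this subsection and in Sections~\ref{sec:gc}--\ref{sec:rays}, we fix $f\in C_c^\infty(X)$ and $\hbar\in(0,1]$ such that
\begin{equation}\label{eq:ID}\tag{ID}
\|(\hbar^2|x|)^{2k}f\|\le A_k\qquad\text{for all }k\ge0.
\end{equation}
Implicit constants may depend on finitely many of the $A_k$. The main example is $\|f\|=1$, $\supp f\subset\{|x|\le R\}$, $\hbar=R^{-1/2}$ and $A_k=1$. We define
\begin{equation}\label{eq:W}
W(s,v)=\hbar^{\frac d2}w(\hbar^3s,\hbar v),\qquad D=-i\hbar\p_s,\qquad P=-\hbar^2\Delta+s^{-1}V .
\end{equation}
Then $\|W(s)\|=\|f\|$, and \eqref{eq:w} reads $DW=PW$. The operator $P$ is the rescaled good commutator. With $s_*=\min\{s,1\}$, we set
\[
U_k=s_*^kD^kW,\qquad\ell=\hbar s_*^{1/2}.
\]
Thus $U_0=W$, and $\ell\le1$ is the length scale of the elliptic operator $s_*P$.

\begin{proposition}[Energy estimates]\label{prop:energy}
For every $k\ge0$ and $s>0$, we have $\|U_k(s)\|\lesssim1$.
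\end{proposition}

The two zones are separated by the level $V=\Lambda$, where
\[
\Lambda=\ell^{-\eps},\qquad0<\eps\le1 .
\]

\begin{proposition}[Two-scale elliptic estimates]\label{prop:ell}
Let $k,n,M\ge0$ be integers.
\begin{enumerate}[leftmargin=*]
\item For all $s>0$, we have $\|U_k\|_\infty\lesssim\ell^{-d/2}$, and the H\"older seminorm of $W$ satisfies $[W]_{C^{1/2}}\lesssim\ell^{-(d+3)/2}$.
\item (Near-collision zone) For $s\le1$, we have $\|U_k\|_{L^2(V\ge\Lambda)}+\|U_k\|_{L^\infty(V\ge\Lambda)}\lesssim\ell^M$.
\item (Separated zone) For $s\le1$ and $\zeta\in C_c^\infty(\R)$, we have $\|\zeta(V/\Lambda)U_k\|_{H^n_\ell}\lesssim\Lambda^n$. If $\supp\zeta\subset(1,\infty)$, the right-hand side may be replaced by $\ell^M$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Asymptotics along rays]\label{prop:rays}
There is $\Gamma_\infty\in C^\infty(X)$, vanishing on $\calC$ and with $\|\Gamma_\infty\|=\|f\|$, such that for all $0<\kappa<1$, integers $m\ge0$ and multi-indices $\alpha$,
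\begin{align}
\|(1+V_\ell)^mW(s)\|_\infty&\lesssim\hbar^{-\frac d2-\kappa}&&\text{for }s\le1,\label{eq:rays1}\\
\|s^{-iV/\hbar}W(s)-\Gamma_\infty\|_\infty&\lesssim\hbar^{-\frac d2-\kappa}(s/\hbar)^{1-\kappa}&&\text{for }s\le\hbar,\label{eq:rays2}\\
\|(1+V)^m\p^\alpha\Gamma_\infty\|_\infty&\lesssim\hbar^{-C(d,m,\alpha)}.\label{eq:rays3}
\end{align}
\end{proposition}

\subsection{Proof of Main Theorem~\ref{thm:1}}
By complex conjugation it suffices to consider $t>0$.

\smallskip\noindent\emph{Step 1: Data in a ball.}
Let $f\in C_c^\infty$ be supported in $\{|x|\le R\}$, with $R\ge1$ and $\|f\|=1$. Take $\hbar=R^{-1/2}$. By \eqref{eq:W},
\[
w(1/t,v)=\hbar^{-\frac d2}W(s,v/\hbar),\qquad s=R^{3/2}/t .
\]
For $s\ge1$ we have $\ell=\hbar$, and use Proposition~\ref{prop:ell}(1). For $s\le1$ we use \eqref{eq:rays1}. This shows that $w(1/t)$ is continuous and that
\begin{equation}\label{eq:R1}
\|w(1/t)\|_\infty\lesssim R^{\frac d2+\kappa}\qquad\text{for all }t>0.
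\end{equation}
If $t\ge R^{3/2}$, then $\ell=R^{1/4}t^{-1/2}\le R^{1/2}t^{-1/3}$. So \eqref{eq:rays1} and \eqref{eq:Vr} give, for integers $\nu\ge0$,
\begin{equation}\label{eq:R2}
|w(1/t,v)|\lesssim R^{\frac d2+\kappa}\big(R^{\frac12}(\rho(v)+t^{-\frac13})\big)^\nu .
\end{equation}
If $t\le R^{3/2}$, then $R^{1/2}t^{-1/3}\ge1$ and \eqref{eq:R2} follows from \eqref{eq:R1}. Taking geometric means extends \eqref{eq:R2} to all real $\nu\ge0$.

Define $\gamma(v)=\hbar^{-d/2}\hbar^{-3iV(v)}\Gamma_\infty(v/\hbar)$, with $\gamma=0$ on $\calC$. It is continuous, and $\|\gamma\|=1$. Since $V(v/\hbar)=\hbar V(v)$ and $s/\hbar=R^2/t$, estimate \eqref{eq:rays2} yields
\begin{equation}\label{eq:R3}
\|t^{iV}w(1/t)-\gamma\|_\infty\lesssim R^{\frac d2+\kappa}\min\{1,R^2/t\}^{1-\kappa}
\end{equation}
for $t\ge R^2$. In particular $\|\gamma\|_\infty\lesssim R^{d/2+\kappa}$ by \eqref{eq:R1}, so \eqref{eq:R3} holds for all $t>0$. Finally, \eqref{eq:rays3} and \eqref{eq:V} give, outside $\calC$,
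\begin{equation}\label{eq:R4}
(1+V)^m|\p^\alpha\gamma|\lesssim R^{C'(d,m,\alpha)}.
\end{equation}

\smallskip\noindent\emph{Step 2: Summation.}
By Step 1, $f\mapsto\gamma=\lim_{t\to\infty}t^{iV}w(1/t)$ is a linear $L^2$-isometry on $C_c^\infty$. Decompose $f\in C_c^\infty$ by a smooth dyadic partition of unity as $f=\sum_Rf_R$, where $R\in\{1,2,4,\dots\}$, $\supp f_R\subset\{|x|\le R\}$ and $\|f_R\|\lesssim R^{-\sigma}\|f\|_{(\sigma)}$.

Summing \eqref{eq:R2}, with $\kappa<\sigma-\frac{d+\nu}2$, gives \eqref{eq:collision}; the case $\nu=0$ is \eqref{eq:decay}. For \eqref{eq:asymp}, choose $\kappa<\min\{1-\delta,\sigma-\frac d2-2\delta\}$. Then the right-hand side of \eqref{eq:R3} is at most $R^{d/2+\kappa+2\delta}t^{-\delta}$, and we can sum again. These bounds extend by density to all $f$ with $\|f\|_{(\sigma)}<\infty$. The approximating solutions and profiles converge both uniformly and in $L^2$, so continuity, the vanishing of $\gamma$ on $\calC$ and the identity $\|\gamma\|=\|f\|$ persist.

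If all the norms $\|f\|_{(\sigma)}$ are finite, we may also sum \eqref{eq:R4}. Then $\gamma$ is smooth outside $\calC$, and each of its derivatives is $O(\rho^m)$ for every $m$. Hence $\gamma$ is smooth on $X$ and vanishes to infinite order on $\calC$. \qed

\section{The good commutator identities}\label{sec:gc}

We need two forms of the commuted equation. In the first, the commutator is a multiple of the potential energy. In the second, it is a multiple of the kinetic energy.

\subsection{Commutation with $D$}
Let $W_k=D^kW$. Applying $D^k$ to $DW=PW$ gives
\begin{equation}\label{eq:gc-early}
DW_k=W_{k+1}=PW_k+F_k,\qquad F_k=\sum_{j=1}^k\frac{k!}{(k-j)!}\Big(\frac{i\hbar}s\Big)^j\frac Vs\,W_{k-j}.
\end{equation}
Multiplying by $s_*^{k+1}$, and setting $\calV=(s_*/s)V$, we obtain at each fixed $s$ the elliptic system
\begin{equation}\label{eq:system}
(-\ell^2\Delta+\calV)U_k=U_{k+1}+\sum_{j<k}c_{kj}\calV U_j,\qquad|c_{kj}|\le k!,
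\end{equation}
where the $c_{kj}$ do not depend on $v$. Note that $\calV=V$ for $s\le1$.

\subsection{Commutation with $sD$}
For $s\le1$, write $s=e^{-\tau}$ and set
\[
T=sD=i\hbar\p_\tau,\qquad K=-\hbar^2e^{-\tau}\Delta,\qquad Y_k=T^kW .
\]
Then $TW=(K+V)W$ and $TK=K(T-i\hbar)$. Therefore
\begin{equation}\label{eq:Yk}
i\hbar\p_\tau Y_k=Y_{k+1}=(K+V)Y_k+KQ_k,\qquad Q_k=\sum_{j=1}^k\binom kj(-i\hbar)^jY_{k-j}.
\end{equation}
Since $s^kD^k=\prod_{j=0}^{k-1}(T+ij\hbar)$, each of the families $(U_j)_{j\le k}$ and $(Y_j)_{j\le k}$ consists of linear combinations of the other, with coefficients bounded uniformly in $\hbar$.

\begin{lemma}[Dissipation at every order]\label{lem:gc}
Let $E_k=\brk{(K+V)Y_k,Y_k}$. Then
\begin{equation}\label{eq:gc-late}
\p_\tau\big(E_k+2\Re\brk{KQ_k,Y_k}\big)=-(2k+1)\brk{KY_k,Y_k}+2\Re\brk{K\tilde Q_k,Y_k},
\end{equation}
where $\tilde Q_k$ is a linear combination of $Y_0,\dots,Y_{k-1}$ with bounded coefficients.
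\end{lemma}

\begin{proof}
We have $\p_\tau K=-K$, and $(K+V)Y_k=i\hbar\p_\tau Y_k-KQ_k$ by \eqref{eq:Yk}. Hence
\[
\p_\tau E_k=-\brk{KY_k,Y_k}-2\Re\brk{KQ_k,\p_\tau Y_k}.
\]
On the other hand,
\[
\p_\tau\,2\Re\brk{KQ_k,Y_k}=2\Re\brk{KQ_k,\p_\tau Y_k}+2\Re\brk{K(\p_\tau Q_k-Q_k),Y_k}.
\]
The terms containing $\p_\tau Y_k$ cancel in the sum. Finally,
\[
\p_\tau Q_k=-\sum_{j=1}^k\binom kj(-i\hbar)^{j-1}Y_{k+1-j},
\]
so $\p_\tau Q_k-Q_k=-kY_k+\tilde Q_k$ with $\tilde Q_k$ as stated.
\end{proof}

\section{Energy estimates}\label{sec:energy}

This section proves Proposition~\ref{prop:energy}.

\smallskip\noindent\emph{Step 1: Early times, $s\ge1$.} Define
\[
M_k^2=\int_1^\infty\|VW_k\|^2\frac{\ud s}s,\qquad e_k(s)=\brk{PW_k,W_k}=\|\hbar\nabla W_k\|^2+s^{-1}\|V^{1/2}W_k\|^2.
\]
Each $M_k$ is finite by Lemma~\ref{lem:hol}(2). Every term of $F_k$ carries a factor $\hbar s^{-2}$, so the Cauchy--Schwarz inequality gives
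\begin{equation}\label{eq:Fk}
\hbar^{-1}\int_1^\infty\|F_k\|\ud s\lesssim\sum_{j<k}M_j .
\end{equation}
By Lemma~\ref{lem:hol}(3) and \eqref{eq:ID}, $\lim_{s\to\infty}\|W_k(s)\|\le A_k$. Since $P$ is symmetric, \eqref{eq:gc-early} and \eqref{eq:Fk} imply
\begin{equation}\label{eq:Wk}
\sup_{s\ge1}\|W_k\|\lesssim1+\sum_{j<k}M_j .
\end{equation}
Next, pair \eqref{eq:gc-early} with $W_k$, and note that $|\brk{F_k,W_k}|\lesssim\sum_{j<k}e_j^{1/2}e_k^{1/2}$. This gives
\begin{equation}\label{eq:ek}
e_k\lesssim\|W_{k+1}\|\|W_k\|+\sum_{j<k}e_j .
\end{equation}

We claim that $M_k+\sup_{s\ge1}e_k\lesssim1$ for every $k$. Assume this for all indices less than $k$. Then \eqref{eq:Wk} gives $\|W_k\|\lesssim1$ and $\|W_{k+1}\|\lesssim1+M_k$, so $e_k\lesssim1+M_k$ by \eqref{eq:ek}. Lemma~\ref{lem:mor} on the intervals $[1,S]$, $S\to\infty$, together with \eqref{eq:Fk}, now gives
\[
M_k^2\lesssim\sup_{s\ge1}e_k^{1/2}\lesssim(1+M_k)^{1/2}.
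\]
Thus $M_k\lesssim1$, and the claim follows. By \eqref{eq:Wk}, the proposition holds for $s\ge1$.

\smallskip\noindent\emph{Step 2: Late times, $s\le1$.}
At $\tau=0$ we have $K+V=P$, so $E_k(0)\lesssim\sum_{j\le k}e_j(1)\lesssim1$. We claim that
\begin{equation}\label{eq:late}
\sup_{\tau\ge0}E_k(\tau)+\int_0^\infty\brk{KY_k,Y_k}\ud\tau\lesssim1 .
\end{equation}
Assume this for all indices less than $k$. As $0\le K\le K+V$, the Cauchy--Schwarz inequality gives
\[
2|\brk{KQ_k,Y_k}|\le\tfrac12E_k+C\sum_{j<k}E_j,\qquad2|\brk{K\tilde Q_k,Y_k}|\le\tfrac12\brk{KY_k,Y_k}+C\sum_{j<k}\brk{KY_j,Y_j}.
\]
Integrating \eqref{eq:gc-late} proves \eqref{eq:late}. Finally, pairing \eqref{eq:Yk} with $Y_{k+1}$ yields
\[
\|Y_{k+1}\|^2\lesssim\sum_{j\le k}E_j^{1/2}E_{k+1}^{1/2}\lesssim1 .
\]
Since also $\|Y_0\|=\|f\|\le A_0$, all the $Y_k$, and hence all the $U_k$, are bounded in $L^2$. \qed

\section{Two-scale elliptic analysis}\label{sec:ell}

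This section proves Proposition~\ref{prop:ell}. We fix $s$, and use only the system \eqref{eq:system}, the fact that $U_k\in H^2$, and the bounds $\|U_k\|\lesssim1$.

\subsection{Pointwise domination by the free resolvent}
Let $G=(1-\ell^2\Delta)^{-1}$ and $G_\calV=(1-\ell^2\Delta+\calV)^{-1}$. Since $\calV\ge0$, the Feynman--Kac formula \cite{Sim82} gives $0\le G_\calV\le G$ in the sense of kernels. By the resolvent identity, in the same sense,
\begin{equation}\label{eq:GVG}
0\le G_\calV\calV G=G-G_\calV\le G .
\end{equation}
Let $S_k=\sum_{j\le k}|U_j|$. By \eqref{eq:system},
\[
|U_k|\le G(|U_k|+|U_{k+1}|)+k!\sum_{j<k}G_\calV(\calV|U_j|).
\]
If $|U_j|\lesssim GS_{j+1}$ for all $j<k$, then \eqref{eq:GVG} bounds the last sum by a multiple of $GS_k$. By induction, $S_k\lesssim GS_{k+1}$ for all $k$. Iterating, we get
\begin{equation}\label{eq:dom}
|U_k|\lesssim G^pS_{k+p}\qquad\text{almost everywhere, for every }p\ge1.
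\end{equation}
Fix an integer $p>d/4$. The operator $G^p$ is convolution with $\ell^{-d}g_p(\cdot/\ell)$, where the Bessel kernel $g_p$ satisfies $\brk{\cdot}^mg_p\in L^2$ for every $m$. By \eqref{eq:dom}, the last inequality in \eqref{eq:Vr}, and Cauchy--Schwarz,
\begin{equation}\label{eq:L2Linf}
\|V_\ell^mU_k\|_\infty\lesssim\ell^{-\frac d2}\sum_{j\le k+p}\|V_\ell^mU_j\|\qquad(m\ge0).
\end{equation}
The case $m=0$ is the first estimate in part (1).

For the second estimate, write $W=G(W+U_1-\calV W)$ and $G=\int_0^\infty e^{-r}e^{r\ell^2\Delta}\ud r$. We have $\|e^{r\Delta}V\|_\infty\lesssim r^{-1/2}$ and $[e^{r\Delta}g]_{C^{1/2}}\lesssim r^{-1/4}\|g\|_\infty$. By the semigroup property, $[e^{r\Delta}(\calV g)]_{C^{1/2}}\lesssim r^{-3/4}\|g\|_\infty$. Therefore
\[
[W]_{C^{1/2}}\lesssim\ell^{-\frac12}(\|W\|_\infty+\|U_1\|_\infty)+\ell^{-\frac32}\|W\|_\infty\lesssim\ell^{-\frac{d+3}2}.
\]

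\subsection{The near-collision zone}
From now on $s\le1$, so that $\calV=V$. We claim that
\begin{equation}\label{eq:moments}
\|V_\ell^{m/2}U_k\|\lesssim1\qquad\text{for all integers }m,k\ge0.
\end{equation}
This holds for $m=0$. Assume it for some $m$ and all $k$. The weight $\omega=V_\ell^{m/2}$ is bounded and Lipschitz, and $\ell|\nabla\omega|\le\frac m2\omega$ by \eqref{eq:Vr}. Pair \eqref{eq:system} with $\omega^2U_k$, and use
\[
\Re\brk{-\ell^2\Delta U_k,\omega^2U_k}=\ell^2\|\nabla(\omega U_k)\|^2-\ell^2\||\nabla\omega|U_k\|^2\ge-\tfrac{m^2}4\|\omega U_k\|^2 .
\]
After an application of Cauchy--Schwarz, we obtain
\[
\|V^{1/2}\omega U_k\|^2\lesssim\|\omega U_k\|^2+\|\omega U_{k+1}\|^2+\sum_{j<k}\|V^{1/2}\omega U_j\|^2 .
\]
Induction on $k$ gives $\|V^{1/2}\omega U_k\|\lesssim1$. Since $V_\ell\le V$, this is \eqref{eq:moments} for $m+1$.

On $\{V\ge\Lambda\}$ we have $\rho+\ell\lesssim\Lambda^{-1}$, and hence $V_\ell\gtrsim\Lambda=\ell^{-\eps}$. Part (2) follows from \eqref{eq:moments} and \eqref{eq:L2Linf}, with $m$ large in terms of $M$ and $\eps$.

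\subsection{The separated zone}
We abbreviate $\zeta(V/\Lambda)$ to $\zeta$. This is a smooth function on $X$ that vanishes near $\calC$. By \eqref{eq:V} and $\ell\Lambda\le1$,
\[
|(\ell\p)^\alpha\zeta|\lesssim1,\qquad|(\ell\p)^\alpha(\zeta V)|\lesssim\Lambda .
\]
By \eqref{eq:system},
\[
(1-\ell^2\Delta)(\zeta U_k)=\zeta\Big(U_k+U_{k+1}-VU_k+\sum_{j<k}c_{kj}VU_j\Big)-2\ell\nabla\cdot\big((\ell\nabla\zeta)U_k\big)+(\ell^2\Delta\zeta)U_k .
\]
Let $\tilde\zeta\in C_c^\infty(\R)$ be equal to $1$ near $\supp\zeta$. On the right we may replace each $U_j$ by $\tilde\zeta U_j$. Taking $H_\ell^{n-1}$ norms gives, for $n\ge0$,
\[
\|\zeta U_k\|_{H_\ell^{n+1}}\lesssim\Lambda\sum_{j\le k+1}\|\tilde\zeta U_j\|_{H^n_\ell}.
\]
Iterate this with nested cutoffs. For any open set $J\subset\R$ containing $\supp\zeta$, we get
\[
\|\zeta U_k\|_{H^n_\ell}\lesssim\Lambda^n\sum_{j\le k+n}\|U_j\|_{L^2(V/\Lambda\in J)}.
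\]
The first assertion of part (3) is the case $J=\R$. The second follows from the case $J=(1,\infty)$ and part (2). \qed

\section{Integration along rays}\label{sec:rays}

This section proves Proposition~\ref{prop:rays}. We work with $s=e^{-\tau}\le1$, so that
\[
i\hbar\p_\tau W=(-\ell^2\Delta+V)W,\qquad\ell^2=\hbar^2s,\qquad\Lambda=\hbar^{-\eps}e^{\eps\tau/2}.
\]
The exponent $\eps$ will be chosen small at the end.

\smallskip\noindent\emph{Step 1: Localization.}
Fix $\chi_0\in C_c^\infty((-1,3))$ with $\chi_0=1$ on $[0,2]$. Let $\chi=\chi_0(V/\Lambda)$ and $g=\chi W$. Then
\begin{equation}\label{eq:g}
i\hbar\p_\tau g=(-\ell^2\Delta+V)g+\calE,\qquad\calE=i\hbar(\p_\tau\chi)W+\ell^2[\Delta,\chi]W .
\end{equation}
By Proposition~\ref{prop:ell}(3), $g$ and its $\tau$-derivatives lie in every $H^n$, locally uniformly in $\tau$. The coefficients in $\calE$ are supported in $\{2\le V/\Lambda\le3\}$, and their derivatives are bounded by powers of $\Lambda\le\ell^{-1}$. Since also $\hbar^{-1}\le\ell^{-1}$, parts (2) and (3) of Proposition~\ref{prop:ell} give
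\begin{equation}\label{eq:negl}
\hbar^{-1}\|\calE\|_{H^n}+\|W-g\|+\|W-g\|_\infty\lesssim\ell^M\qquad\text{for all }n,M.
\end{equation}

\smallskip\noindent\emph{Step 2: Ordinary derivatives.}
We claim that
\begin{equation}\label{eq:Hn}
\|g(\tau)\|_{H^n_\hbar}\lesssim\Lambda^{2n}\qquad\text{for all }n\ge0,\ \tau\ge0.
\end{equation}
This is clear for $n=0$. At $\tau=0$ we have $\ell=\hbar$, so there it follows from Proposition~\ref{prop:ell}(3). Assume \eqref{eq:Hn} for orders less than $n$, and apply $(\hbar\p)^\alpha$ with $|\alpha|=n$ to \eqref{eq:g}. On the support of $g$ we have $|\p^\beta V|\lesssim\Lambda^{1+|\beta|}$. Hence
\[
\hbar^{-1}\|[(\hbar\p)^\alpha,V]g\|\lesssim\sum_{j=1}^n\hbar^{j-1}\Lambda^{1+j}\|g\|_{H_\hbar^{n-j}}\lesssim\Lambda^{2n}.
\]
The operator $-\ell^2\Delta+V$ is symmetric, so this bound and \eqref{eq:negl} give
\[
\|(\hbar\p)^\alpha g(\tau)\|\lesssim\Lambda(0)^{2n}+\int_0^\tau\Lambda(\tau')^{2n}\ud\tau'\lesssim\Lambda(\tau)^{2n}.
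\]
This proves \eqref{eq:Hn}. By the Sobolev inequality with $\lfloor d/2\rfloor+1$ derivatives,
\begin{equation}\label{eq:gLinf}
\|(\hbar\p)^\alpha g\|_\infty\lesssim\hbar^{-\frac d2}\Lambda^{2|\alpha|+d+2}.
\end{equation}

\smallskip\noindent\emph{Step 3: The equation along rays.}
The function $\Gamma=e^{i\tau V/\hbar}g=s^{-iV/\hbar}g$ is smooth on $X$, is supported in $\{V\le3\Lambda\}$, and satisfies
\begin{equation}\label{eq:Gamma}
i\p_\tau\Gamma=e^{i\tau V/\hbar}\Big(-\frac s\hbar\,\hbar^2\Delta g+\hbar^{-1}\calE\Big).
\end{equation}
Let $m'=m+d+6$. From \eqref{eq:negl}, \eqref{eq:gLinf} and $\ell^2\le s/\hbar$, we obtain
\begin{equation}\label{eq:Gamma2}
\|(1+V)^m\Gamma\|_\infty\lesssim\hbar^{-\frac d2}\Lambda^{m'},\qquad\|(1+V)^m\p_\tau\Gamma\|_\infty\lesssim\hbar^{-\frac d2}\frac s\hbar\Lambda^{m'}.
\end{equation}
Choose $\eps\le2\kappa/(3m')$, and note that $\Lambda=\hbar^{-3\eps/2}(s/\hbar)^{-\eps/2}$.

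For $\hbar\le s\le1$, the first bound in \eqref{eq:Gamma2} is $O(\hbar^{-d/2-\kappa})$. For $s\le\hbar$, the second is $O(\hbar^{-d/2-\kappa}(s/\hbar)^{1-\kappa})$, which is integrable with respect to $\ud\tau=\ud s/s$. Consequently $\|(1+V)^m\Gamma\|_\infty\lesssim\hbar^{-d/2-\kappa}$ for all $s\le1$. Moreover, $\Gamma$ converges uniformly to a limit $\Gamma_\infty$ that vanishes on $\calC$, at the rate in \eqref{eq:rays2}. Together with \eqref{eq:negl} and $V_\ell\lesssim\ell^{-1}$, this proves \eqref{eq:rays1} and \eqref{eq:rays2}. It also shows that $\Gamma_\infty=\lim_{s\to0}s^{-iV/\hbar}W(s)$ does not depend on $\eps$.

By \eqref{eq:Hn} and \eqref{eq:Gamma}, $\|\p_\tau\Gamma\|\lesssim(s/\hbar)\Lambda^4$. So the convergence also holds in $L^2$, and $\|\Gamma_\infty\|=\|f\|$.

Finally, on the support of $g$ we have $|\p^\beta e^{i\tau V/\hbar}|\lesssim(\hbar^{-1}(1+\tau)\Lambda^2)^{|\beta|}$. Differentiating \eqref{eq:Gamma} and using \eqref{eq:gLinf} gives
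\[
\|(1+V)^m\p^\alpha\p_\tau\Gamma\|_\infty\lesssim\hbar^{-C}(1+\tau)^{|\alpha|}\Lambda^Ce^{-\tau},\qquad\|(1+V)^m\p^\alpha\Gamma|_{\tau=0}\|_\infty\lesssim\hbar^{-C},
\]
with $C$ depending only on $d,m,\alpha$. Taking $\eps\le1/C$ and integrating in $\tau$ shows that $\Gamma_\infty$ is smooth and satisfies \eqref{eq:rays3}. \qed

\section{Proof of Main Theorem~\ref{thm:2}}\label{sec:gamow}

By Main Theorem~\ref{thm:1} and density, we may assume that $f\in C_c^\infty$ and $\|e^{\lambda|x|^2}f\|=1$. Then \eqref{eq:ID} holds with $\hbar=1$ and with $A_k$ depending only on $k$ and $\lambda$. In this case $W=w$. Constants in this section may depend on $\lambda$.

\smallskip\noindent\emph{Step 1: Contraction along complex rays.}
By Lemma~\ref{lem:hol}, $\tilde w(\tau)=w(e^{-\tau})$ is holomorphic in the strip $|\Im\tau|<\pi/2$, and
\[
i\p_\tau\tilde w=(-e^{-\tau}\Delta+V)\tilde w .
\]
Let $\vartheta=\min\{1,\lambda\}$. Lemma~\ref{lem:hol}(1) with $s_1=1/2$ gives $\|\tilde w(i\vartheta)\|\lesssim1$. For real $\tau_1$,
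\[
\p_{\tau_1}\|\tilde w(\tau_1+i\vartheta)\|^2=-2e^{-\tau_1}\sin\vartheta\,\|\nabla\tilde w(\tau_1+i\vartheta)\|^2\le0 .
\]
Hence $\|\tilde w(\tau_1+i\vartheta)\|\lesssim1$ for all $\tau_1\ge0$.

\smallskip\noindent\emph{Step 2: Return to the real axis.}
Fix $t=e^{\tau_1}\ge1$ and set $b=t^{-1/3}$. The function $y(r)=\tilde w(\tau_1+i(\vartheta-r))$, $0\le r\le\vartheta$, solves the parabolic equation
\[
\p_ry=t^{-1}e^{-i(\vartheta-r)}\Delta y-Vy .
\]
Let $\psi=c_0V_b$, a bounded Lipschitz function. Since $\cos(\vartheta-r)\ge\frac12$ and $r\le1$, integration by parts and Cauchy--Schwarz give
\[
\tfrac12\p_r\|e^{r\psi}y\|^2\le\int\big(\psi-V+2t^{-1}|\nabla\psi|^2\big)e^{2r\psi}|y|^2\ud v .
\]
By \eqref{eq:Vr}, $t^{-1}|\nabla\psi|^2\lesssim c_0^2b^3V_b^4\lesssim c_0^2V_b$. So the right-hand side is nonpositive if $c_0$ is small. Taking $r=\vartheta$, we obtain, with $c_1=c_0\vartheta$,
\begin{equation}\label{eq:agmon}
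\|e^{c_1V_b}w(1/t)\|\lesssim1 .
\end{equation}

\smallskip\noindent\emph{Step 3: A pointwise bound with polynomial loss.}
Fix $v\notin\calC$ and let $Z=V_b(v)$. By \eqref{eq:Vr}, $V_b\ge Z/2$ on the ball of radius $b$ around $v$. We compare $w(1/t,v)$ with its average over a concentric ball of radius $r\le b$. By Proposition~\ref{prop:ell}(1) and \eqref{eq:agmon},
\[
|w(1/t,v)|\lesssim t^{\frac{d+3}4}r^{\frac12}+r^{-\frac d2}e^{-c_1Z/2}.
\]
Choosing $r=be^{-c_1Z/(d+1)}$ gives
\begin{equation}\label{eq:lossy}
|w(1/t,v)|\lesssim t^{C_0}e^{-c_2V_b(v)},\qquad C_0=\tfrac{d+3}4,\quad c_2=\tfrac{c_1}{2(d+1)}.
\end{equation}

\smallskip\noindent\emph{Step 4: Removal of the loss.}
By \eqref{eq:asymp},
\begin{equation}\label{eq:mod}
\big||w(1/t,v)|-|\gamma(v)|\big|\lesssim t^{-1/2}\qquad\text{for }t\ge1.
\end{equation}
By \eqref{eq:V} and \eqref{eq:Vr}, there is $c_3>0$ such that $V_b(v)\ge c_3V(v)$ whenever $t^{1/3}\ge V(v)$. Take $t=e^{c_4V(v)}$ with $c_4=c_2c_3/(2C_0)$. If $V(v)$ is large, then $t^{1/3}\ge V(v)$, and \eqref{eq:lossy} and \eqref{eq:mod} give
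\[
|\gamma(v)|\lesssim e^{-c_2c_3V(v)/2}+e^{-c_4V(v)/2}.
\]
Since $\gamma$ is bounded, we conclude that $|\gamma|\lesssim e^{-c_5V}$ everywhere, for some $c_5>0$. This is the asserted bound on $\gamma$.

Now let $t\ge1$ be arbitrary, and again write $Z=V_b(v)\le V(v)$. If $t^{C_0}\le e^{c_2Z/2}$, then \eqref{eq:lossy} gives $|w(1/t,v)|\lesssim e^{-c_2Z/2}$. Otherwise, \eqref{eq:mod} gives $|w(1/t,v)|\lesssim e^{-c_5Z}+e^{-c_2Z/(4C_0)}$. Since $Z\simeq(\rho(v)+t^{-1/3})^{-1}$, this is the asserted bound on $u$ outside $\calC$. It extends to $\calC$ by continuity. \qed

\appendix
\section{Optimality of the exponents}\label{sec:opt}

\begin{proposition}\label{prop:opt1}
If $\sigma\le d/2$ and $t\ne0$, there is no constant $C$ such that $\|e^{-itH}f\|_\infty\le C\|f\|_{(\sigma)}$ for all $f\in C_c^\infty$.
\end{proposition}

\begin{proof}
We may assume $t>0$. Fix $f\in C_c^\infty$ and $\xi\notin\calC$, and let $f_n=e^{in\xi\cdot x}f$. By Duhamel's formula and Galilean invariance,
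\[
\|e^{-itH}f_n-e^{it\Delta}f_n\|\le\int_0^t\|V(\cdot+2nt'\xi)\,e^{it'\Delta}f\|\ud t'.
\]
By \eqref{eq:kato}, the integrand is $O(\|\nabla f\|)$. It tends to zero for each $t'>0$, as one sees by approximating $e^{it'\Delta}f$ in $H^1$ by compactly supported functions. So the integral tends to zero.

Up to a translation and a phase, $e^{it\Delta}f_n$ equals $e^{it\Delta}f$. Also $\|f_n\|_{(\sigma)}=\|f\|_{(\sigma)}$. The supposed estimate would therefore imply $\|e^{it\Delta}f\|_\infty\le C\|f\|_{(\sigma)}$ for all $f\in C_c^\infty$. Evaluating at $x=0$ forces $\brk{x}^{-\sigma}\in L^2$, that is, $\sigma>d/2$.
\end{proof}

\begin{proposition}\label{prop:opt2}
Let $B$ be a closed ball disjoint from $\calC$, and let $f\in C_c^\infty$ be nonnegative, nonzero and supported in $B$. If $\beta>1/3$, then $\sup_B|e^{-itH}f|$ is not $O(e^{-t^\beta})$ as $t\to\infty$.
\end{proposition}

\begin{proof}
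Suppose otherwise; we may assume $\beta<1$. Since $H\ge0$, the function $\Phi(t)=\brk{e^{-itH}f,f}$ is bounded and holomorphic in the lower half-plane, and continuous up to the boundary. On the real axis, $|\Phi(t)|=|\Phi(-t)|\lesssim e^{-|t|^\beta}$. By the Phragm\'en--Lindel\"of principle, $\Phi(t)e^{(it)^\beta}$ is bounded in the lower half-plane. Taking $t=-2ir$ gives
\begin{equation}\label{eq:heat}
\|e^{-rH}f\|^2\lesssim e^{-(2r)^\beta}.
\end{equation}

Let $r\ge2$, $x\in B$ and $y\in r^{2/3}B$. At time $\theta r$, the Brownian bridge from $x$ to $y$ is an isotropic Gaussian whose mean lies in $(1-\theta+\theta r^{2/3})B$. By Newton's theorem in each variable $x^a$, the expectation of $V$ is at most its value at the mean, which is $\lesssim(1-\theta+\theta r^{2/3})^{-1}$. The Feynman--Kac formula and Jensen's inequality give
\[
e^{-rH}(x,y)\ge(4\pi r)^{-\frac d2}\exp\Big(-\frac{|x-y|^2}{4r}-Cr\int_0^1\frac{\ud\theta}{1-\theta+\theta r^{2/3}}\Big)\ge e^{-C'r^{1/3}\log r}.
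\]
Hence $\|e^{-rH}f\|^2\gtrsim e^{-2C'r^{1/3}\log r}$, which contradicts \eqref{eq:heat} for large $r$.
\end{proof}

\begin{thebibliography}{BTVZ}

\bibitem[Agm]{Agm} S.~Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton University Press, 1982.

\bibitem[BC]{BC} E.~Balslev and J.-M.~Combes, Spectral properties of many-body Schr\"odinger operators with dilatation-analytic interactions, \emph{Comm. Math. Phys.} 22 (1971).

\bibitem[BTVZ]{BTVZ} A.~Black, E.~Toprak, B.~Vergara and J.~Zou, Pointwise decay for radial solutions of the Schr\"odinger equation with a repulsive Coulomb potential, arXiv:2309.01313.

\bibitem[CGV]{CGV} S.~Cuccagna, V.~Georgiev and N.~Visciglia, Decay and scattering of small solutions of pure power NLS in $\R$ with $p>3$ and with a potential, \emph{Comm. Pure Appl. Math.} 67 (2014).

\bibitem[Der]{Der} J.~Derezi\'nski, Asymptotic completeness of long-range $N$-body quantum systems, \emph{Ann. of Math.} 138 (1993).

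\bibitem[Dol]{Dol} J.~D.~Dollard, Asymptotic convergence and the Coulomb interaction, \emph{J. Math. Phys.} 5 (1964).

\bibitem[GJZ]{GJZ} X.~Gao, Q.~Jia and J.~Zhang, Sharp dispersive estimates for the Schr\"odinger equation with an attractive Coulomb potential, arXiv:2609.13639.

\bibitem[GIS]{GIS} C.~G\'erard, H.~Isozaki and E.~Skibsted, $N$-body resolvent estimates, \emph{J. Math. Soc. Japan} 48 (1996).

\bibitem[HK]{HK} N.~Hayashi and K.~Kato, Analyticity in time and smoothing effect of solutions to nonlinear Schr\"odinger equations, \emph{Comm. Math. Phys.} 184 (1997).

\bibitem[HO87]{HO87} N.~Hayashi and T.~Ozawa, Time decay of solutions to the Cauchy problem for time-dependent Schr\"odinger--Hartree equations, \emph{Comm. Math. Phys.} 110 (1987).

\bibitem[HO89]{HO89} N.~Hayashi and T.~Ozawa, Time decay for some Schr\"odinger equations, \emph{Math. Z.} 200 (1989).

\bibitem[HS]{HS} I.~Herbst and E.~Skibsted, Free channel Fourier transform in the long-range $N$-body problem, \emph{J. Anal. Math.} 65 (1995).

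\bibitem[Hon]{Hon} Y.~Hong, Strichartz estimates for $N$-body Schr\"odinger operators with small potential interactions, \emph{Discrete Contin. Dyn. Syst.} 37 (2017).

\bibitem[IT]{IT} M.~Ifrim and D.~Tataru, Global bounds for the cubic nonlinear Schr\"odinger equation (NLS) in one space dimension, \emph{Nonlinearity} 28 (2015).

\bibitem[KY]{KY} T.~Kato and K.~Yajima, Some examples of smooth operators and the associated smoothing effect, \emph{Rev. Math. Phys.} 1 (1989).

\bibitem[Lav]{Lav} R.~Lavine, Commutators and scattering theory I. Repulsive interactions, \emph{Comm. Math. Phys.} 20 (1971).

\bibitem[LS]{LS} H.~Lindblad and A.~Soffer, Scattering and small data completeness for the critical nonlinear Schr\"odinger equation, \emph{Nonlinearity} 19 (2006).

\bibitem[Miz]{Miz} H.~Mizutani, Strichartz estimates for Schr\"odinger equations with slowly decaying potentials, \emph{J. Funct. Anal.} 279 (2020).

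\bibitem[Nak]{Nak} S.~Nakamura, Low energy asymptotics for Schr\"odinger operators with slowly decreasing potentials, \emph{Comm. Math. Phys.} 161 (1994).

\bibitem[OPT]{OPT} S.-J.~Oh, F.~Pasqualotto and N.~Tang, The good commutator approach to global asymptotics for the Schr\"odinger equation with variable coefficients, arXiv:2608.00268.

\bibitem[Oz]{Oz} T.~Ozawa, New $L^p$-estimates for solutions to the Schr\"odinger equations and time asymptotic behavior of observables, \emph{Publ. Res. Inst. Math. Sci.} 25 (1989).

\bibitem[RT]{RT} I.~Rodnianski and T.~Tao, Effective limiting absorption principles, and applications, \emph{Comm. Math. Phys.} 333 (2015).

\bibitem[SS]{SS} I.~M.~Sigal and A.~Soffer, Asymptotic completeness of $N$-particle long-range scattering, \emph{J. Amer. Math. Soc.} 7 (1994).

\bibitem[Sim82]{Sim82} B.~Simon, Schr\"odinger semigroups, \emph{Bull. Amer. Math. Soc.} 7 (1982).

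\bibitem[Sim92]{Sim92} B.~Simon, Best constants in some operator smoothness estimates, \emph{J. Funct. Anal.} 107 (1992).

\bibitem[Ski]{Ski} E.~Skibsted, Propagation estimates for $N$-body Schr\"odinger operators, \emph{Comm. Math. Phys.} 142 (1991).

\bibitem[SW]{SW} E.~Skibsted and X.~P.~Wang, Spectral analysis of $N$-body Schr\"odinger operators at two-cluster thresholds, arXiv:2304.11904.

\bibitem[Wan]{Wan} X.~P.~Wang, Gevrey estimates of the resolvent and sub-exponential time-decay for the heat and Schr\"odinger semigroups, \emph{J. Math. Pures Appl.} 135 (2020).

\bibitem[Xie]{Xie} M.~Xie, Modified scattering for the 3D Hartree equation with singular external potentials, arXiv:2610.32939.

\bibitem[Yaf]{Yaf} D.~R.~Yafaev, The low energy scattering for slowly decreasing potentials, \emph{Comm. Math. Phys.} 85 (1982).

\end{thebibliography}

\end{document}
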